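\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}
\usepackage[left=1in,right=1in,top=1in,bottom=1.5in]{geometry}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[subsection]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lm}[dfn]{Lemma}
\newtheorem{crl}[dfn]{Corollary}
\newtheorem{prob}[dfn]{Problem}
\newtheorem{thml}{Theorem}
\renewcommand*{\thethml}{\Alph{thml}}
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{prop}{Claim}

\title{Convexity is necessary in the Shi--Tam inequality}
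\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Shi and Tam, a strictly convex Euclidean domain has the largest total mean curvature among all compact 3-manifolds with the same boundary metric, non-negative scalar curvature and mean-convex boundary. We prove that a mean-convex domain has this property only if it is convex. We obtain the same characterization in hyperbolic space, and show that the hyperbolic Brown--York mass vector of a strictly convex surface can be spacelike.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Total mean curvature of Euclidean domains}

All manifolds and metrics in this paper are smooth. A \emph{domain} is compact, connected and has smooth boundary. The mean curvature is the sum of the principal curvatures, with the sign that makes it positive for a Euclidean ball. \emph{Mean-convex} means that it is strictly positive, and \emph{strictly convex} means that all principal curvatures are strictly positive.

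\begin{dfn}
Let $(\Sigma,\gamma)$ be a closed Riemannian manifold and $R_0\in\R$. An \emph{$R_0$-fill-in} of $(\Sigma,\gamma)$ is a compact connected orientable Riemannian manifold with scalar curvature at least $R_0$, whose boundary is mean-convex and is identified isometrically with $(\Sigma,\gamma)$.
\end{dfn}

We write $H$ for the mean curvature of the boundary of a fill-in. Our starting point is the positivity of the Brown--York mass, proved by Shi and Tam~\cite{ST1}:

\begin{thm}
\label{st1}
Let $\Sigma$ be the boundary of a strictly convex domain in $\E^3$, with induced metric $\gamma$ and mean curvature $H_0$. Then every $0$-fill-in of $(\Sigma,\gamma)$ satisfies
\begin{equation}
\label{st}
\int_\Sigma H\leq\int_\Sigma H_0.
\end{equation}
\end{thm}

The hypotheses on the two sides of~\eqref{st} are not symmetric. The fill-in only has to be mean-convex, while the Euclidean domain has to be convex. In the proof, convexity serves to foliate the exterior of the domain by parallel surfaces, and it is not clear from the proof that it is really needed. The following question goes back to the work of Shi and Tam; see the discussion in~\cite{HM}.

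\begin{prob}
\label{prob1}
Does~\eqref{st} hold when $\Sigma$ is the boundary of an arbitrary mean-convex Euclidean domain?
\end{prob}

There is evidence in favour of a positive answer. Eichmair, Miao and Wang~\cite{EMW} proved~\eqref{st} in dimensions up to seven for star-shaped mean-convex hypersurfaces of positive scalar curvature. Starting from ambient dimension four, these need not be convex. Hijazi and Montiel~\cite{HM} removed convexity altogether from a weaker inequality: for spin fill-ins inducing the same spin structure on $\Sigma$ as the Euclidean domain,
\begin{equation}
\label{hm}
\int_\Sigma H\leq\int_\Sigma\frac{H_0^2}{H}.
\end{equation}
In particular, a fill-in of this kind with $H\geq H_0$ everywhere must have $H=H_0$.

We show that the answer is nevertheless negative. In dimension three it is negative for every domain that is not convex.

\begin{thml}
\label{A}
Let $\Omega\subset\E^3$ be a mean-convex domain with boundary $(\Sigma,\gamma)$. Inequality~\eqref{st} holds for all $0$-fill-ins of $(\Sigma,\gamma)$ if and only if $\Omega$ is convex. If $\Omega$ is not convex, then \eqref{st} is violated by scalar-flat metrics on $\Omega$ that are arbitrarily $C^\infty$-close to the Euclidean metric.
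\end{thml}

Counterexamples exist in all dimensions and can be almost round.

\begin{crl}
\label{alldim}
For every $n\geq3$ there are mean-convex star-shaped domains in $\E^n$, with boundary arbitrarily $C^1$-close to the unit sphere, for which~\eqref{st} fails.
\end{crl}

For an arbitrary closed surface $(\Sigma,\gamma)$, Mantoulidis and Miao~\cite{MM} studied the supremum of $\int_\Sigma H$ over all $0$-fill-ins. We denote it by $\Lambda(\Sigma,\gamma)$. They proved that a fill-in attaining it is flat. This leaves open which flat fill-ins do attain it. We prove that their boundary must be convex.

\begin{crl}
\label{lambda}
Let $(\Sigma,\gamma)$ be a closed connected orientable surface.

(1) If the Gaussian curvature of $\gamma$ is negative somewhere, then $\Lambda(\Sigma,\gamma)$ is not attained. In particular, it is never attained in genus at least two.

(2) If $\Sigma$ is a sphere, then $\Lambda(\Sigma,\gamma)$ is attained if and only if $(\Sigma,\gamma)$ is isometric to the boundary of a convex domain in $\E^3$ with $H_0>0$.
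\end{crl}

\subsection{Hyperbolic and static domains}

Consider $\Hy^3$ as the upper hyperboloid in the Minkowski space $\R^{1,3}$, and let $\mathbf x=(x_0,x_1,x_2,x_3)$ be the position vector. For $o\in\Hy^3$ put
$$V_o:=\cosh\dist(o,\cdot)=-\langle o,\mathbf x\rangle.$$
Building on a result of Wang and Yau~\cite{WY}, Shi and Tam~\cite{ST2} proved

\begin{thm}
\label{st2}
Let $\Omega\subset\Hy^3$ be a strictly convex domain with boundary $(\Sigma,\gamma)$ and mean curvature $H_0$, containing $o=(1,0,0,0)$ in its interior. There is a constant $\alpha>1$, depending on $\Omega$, such that for every $(-6)$-fill-in of $(\Sigma,\gamma)$ the vector $\int_\Sigma(H_0-H)(\alpha x_0,x_1,x_2,x_3)$ is zero or future-directed causal. In particular,
\begin{equation}
\label{sth}
\int_\Sigma V_oH\leq\int_\Sigma V_oH_0.
\end{equation}
\end{thm}

Moving $\Omega$ by an isometry gives~\eqref{sth} for every interior point $o$. The factor $\alpha$ breaks the Lorentz invariance, and the natural object is the \emph{mass vector}
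$$\mathbf m:=\int_\Sigma(H_0-H)\,\mathbf x.$$
Whether one can take $\alpha=1$ was left open in~\cite{ST2}; see also~\cite{Kwo,HMR}.

\begin{prob}
\label{prob2}
Under the hypotheses of Theorem~\ref{st2}, is $\mathbf m$ always zero or future-directed causal?
\end{prob}

The answer is again negative.

\begin{thml}
\label{B}
Let $\Omega\subset\Hy^3$ be a mean-convex domain with boundary $(\Sigma,\gamma)$.

(1) Inequality~\eqref{sth} holds for all $(-6)$-fill-ins and all interior points $o$ of $\Omega$ if and only if $\Omega$ is convex.

(2) Assume that $\Omega$ is convex and that some principal curvature of $\Sigma$ is smaller than $1$ at some point. Then there are $(-6)$-fill-ins with spacelike mass vector. They can be taken to be metrics on $\Omega$ of scalar curvature $-6$, arbitrarily $C^\infty$-close to the hyperbolic metric.
\end{thml}

For instance, (2) applies to a sufficiently flattened ellipsoid centered at the origin of the Klein model, which is strictly convex.

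Both theorems come from one statement. Let $(\Omega,g)$ be a compact Riemannian manifold with boundary $\Sigma$, outward unit normal $\nu$, induced metric $\gamma$, second fundamental form $\II$ and mean curvature $H_0$. A function $V$ on $\Omega$ is a \emph{static potential} if
$$\nabla^2V-(\Delta V)g-V\Ric=0.$$
Examples are $V=1$ on a Ricci-flat manifold and $V=V_o$ on hyperbolic space. Define two symmetric tensors on $\Sigma$:
\begin{equation}
\label{P}
T:=H_0\gamma-\II,\qquad P:=VT+(\partial_\nu V)\gamma.
\end{equation}
If $\Sigma$ is a surface, then $T$ has the same eigenvalues as $\II$. Our main result is

\begin{thml}
\label{C}
Let $(\Omega,g)$ be a compact connected manifold of dimension $n\geq3$ with non-empty boundary $\Sigma$, constant scalar curvature $R_0$ and a static potential $V>0$. Assume that $P$ has a negative eigenvalue at some point of $\Sigma$. Then there is a smooth family of metrics $g_t$ on $\Omega$, $|t|<\e$, such that

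(1) $g_0=g$, and every $g_t$ has scalar curvature $R_0$ and induces $\gamma$ on $\Sigma$;

(2) the function $m(t):=\int_\Sigma VH_{g_t}$ satisfies $m'(0)=0$ and $m''(0)>0$.
\end{thml}

\begin{rmk}
A ball of radius $r<\pi/2$ in the unit $n$-sphere has the static potential equal to the cosine of the distance to its center. Here $P=((n-2)\cos r\cot r-\sin r)\gamma$, and $V$ is constant on $\Sigma$. So if $\tan^2r>n-2$, the ball does not maximize $\int_\Sigma H$ among $n(n-1)$-fill-ins, although it is strictly convex.
\end{rmk}

\subsection{Related work}

The idea of our proof is taken from the rigidity theory of convex polyhedra, in the form given by Prosanov~\cite{Pro} after Volkov~\cite{Vol} and Bobenko--Izmestiev~\cite{BoIz}. There one fixes the metric of the boundary, changes the heights of its vertices, and lets the interior become singular in order to accommodate the change. The process is controlled by the discrete Hilbert--Einstein functional. Its derivative in the length of a boundary edge $e$ is the exterior dihedral angle $\theta_e$. Its Hessian in the heights is, up to terms of order zero, a graph Laplacian in which the weight of $e$ has the sign of $\theta_e$. For convex boundary the functional is therefore concave, and the non-singular manifold is its maximum; see~\cite[Subsections 4.4--4.6]{Pro}. A smooth version of this second variation was used by Izmestiev~\cite{Izm} to prove the infinitesimal rigidity of convex surfaces.

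We regard~\eqref{st} as a maximization principle of the same kind, and run the argument in the opposite direction. The tensor $P$ plays the role of the angles $\theta_e$. We move the boundary by a height function $f$ and deform the interior so as to restore the boundary metric. The second variation turns out to be $-\int_\Sigma P(\nabla f,\nabla f)$ plus an error. The point is that the error, which includes the cost of restoring the scalar curvature, is negligible when everything is concentrated near one boundary point.

The first variation of $\int_\Sigma H$ among metrics of constant scalar curvature with fixed boundary metric was studied by Miao, Shi and Tam~\cite{MST}. Deformations generated to first order by a vector field that moves the boundary were used by Brendle, Marques and Neves~\cite{BMN} to disprove Min-Oo's conjecture. On the hemisphere $V$ vanishes on the boundary, and their gain corresponds to the second summand of $P$. The definiteness of $T$ is also known to matter for the Dirichlet problem for the Einstein equations; see~\cite{Wit}. Weighted inequalities with a static reference manifold are proved in~\cite{LM} under convexity assumptions.

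There is no conflict between Theorem~\ref{A} and~\eqref{hm}. Along our deformations $H-H_0$ changes sign and has order $t$, whereas the gain in its integral has order $t^2$.

\subsection{Further work directions}

In $\E^n$ with $n\geq4$ we only obtain a necessary condition, namely $T\geq0$. The hypersurfaces of~\cite{EMW} satisfy $T>0$, since for them $H_0>|\II|$.

\begin{prob}
Does~\eqref{st} hold for every mean-convex domain in $\E^n$ with $T\geq0$?
\end{prob}

Theorem~\ref{B} reduces Problem~\ref{prob2} to domains with all principal curvatures at least $1$, and we do not decide that case. We also do not know whether~\eqref{st} holds for all mean-convex domains in $\E^3$ after multiplying its right-hand side by a universal constant.

\vskip+0.2cm

Section~\ref{prelim} collects the linearization formulas and describes how we correct the scalar curvature. In Section~\ref{main} we define the deformation, state two main lemmas about it, and deduce all the results above from them. The main lemmas are proved in Section~\ref{lemmas}.

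\section{Preliminaries}
\label{prelim}

Throughout, $\Omega$ is a compact connected manifold of dimension $n\geq3$ with non-empty boundary $\Sigma$. We use $\II(Y,Z)=\langle\nabla_Y\nu,Z\rangle$ and $\Delta=\tr\nabla^2$. For a function on $\Sigma$, the symbols $\nabla$ and $\Delta_\gamma$ refer to the induced metric. We say that a symmetric 2-tensor $h$ on $\Omega$ \emph{preserves the boundary metric} if $h(Y,Z)=0$ for all $Y,Z$ tangent to $\Sigma$.

\subsection{Linearizations}

The derivatives of the scalar curvature and of the mean curvature of $\Sigma$ at a metric $g$ in a direction $h$ are given by the standard formulas (see, e.g.,~\cite{MT})
\begin{align}
DR(h)&=\dv\dv h-\Delta\tr h-\langle\Ric,h\rangle,\label{DR}\\
2DH(h)&=\partial_\nu\tr h-(\dv h)(\nu)-\dv_\gamma Y-\langle\II,h|_\Sigma\rangle.\label{DH}
\end{align}
Here $h|_\Sigma$ is the restriction of $h$ to $T\Sigma$, and $Y$ is the vector field on $\Sigma$ dual to the restriction of $h(\nu,\cdot)$. If $X$ is a vector field on $\Omega$ that equals $f\nu$ on $\Sigma$, then
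\begin{equation}
\label{lie}
\begin{gathered}
(\Lie_Xg)|_\Sigma=2f\,\II,\qquad DR(\Lie_Xg)=X(R),\\
DH(\Lie_Xg)=-\Delta_\gamma f-\big(|\II|^2+\Ric(\nu,\nu)\big)f.
\end{gathered}
\end{equation}
For a function $W$ on $\Omega$ put
$$L_g^*W:=\nabla^2W-(\Delta W)g-W\Ric.$$

\begin{lm}
\label{green}
If $h$ preserves the boundary metric, then for every function $W$
$$\int_\Omega W\,DR(h)+2\int_\Sigma W\,DH(h)=\int_\Omega\langle L_g^*W,h\rangle.$$
\end{lm}

\begin{proof}
Integrating~\eqref{DR} by parts twice, we see that $\int_\Omega W\,DR(h)-\int_\Omega\langle L_g^*W,h\rangle$ equals
$$\int_\Sigma\Big(W\big((\dv h)(\nu)-\partial_\nu\tr h\big)-h(\nabla W,\nu)+(\tr h)\,\partial_\nu W\Big).$$
On $\Sigma$ we have $\tr h=h(\nu,\nu)$, so the last two terms add up to $-Y(W)$. Adding $2\int_\Sigma W\,DH(h)$ and using~\eqref{DH}, we are left with $-\int_\Sigma\dv_\gamma(WY)=0$.
\end{proof}

\begin{lm}
\label{ident}
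For every metric $g$, with scalar curvature $R$ and boundary mean curvature $H$, and for every function $W$ we have
\begin{gather}
\dv L_g^*W=-\tfrac12W\,dR,\label{bianchi}\\
(L_g^*W)(\nu,\nu)=-\Delta_\gamma W-H\,\partial_\nu W-\tfrac12W\big(R-R_\gamma+H^2-|\II|^2\big)\quad\text{on }\Sigma,\label{normal}
\end{gather}
where $R_\gamma$ is the scalar curvature of the induced metric.
\end{lm}

\begin{proof}
The first identity follows from $\dv\nabla^2W=d\Delta W+\Ric(\nabla W,\cdot)$ and $\dv\Ric=\frac12dR$. The second follows from $\Delta W=\nabla^2W(\nu,\nu)+\Delta_\gamma W+H\partial_\nu W$ and the Gauss equation $2\Ric(\nu,\nu)=R-R_\gamma+H^2-|\II|^2$.
\end{proof}

\subsection{Conformal correction}

Let $g$ have constant scalar curvature $R_0$. By~\eqref{DR},
$$DR(vg)=Jv,\qquad\text{where}\quad J:=-(n-1)\Delta-R_0.$$
Assume that there is a function $V$, positive on all of $\Omega$, with $JV=0$. A positive static potential has this property, because $\tr L_g^*V=JV$. If $R_0=0$, one can always take $V=1$. For $v$ vanishing on $\Sigma$, integration by parts gives
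$$\int_\Omega vJv=(n-1)\int_\Omega V^2|\nabla(v/V)|^2.$$
By the Poincar\'e inequality there is therefore $c>0$ such that
\begin{equation}
\label{coercive}
\int_\Omega vJv\geq c\,\|v\|_{W^{1,2}(\Omega)}^2
\end{equation}
for all such $v$. In particular, the Dirichlet problem for $J$ is uniquely solvable.

\begin{lm}
\label{correct}
Under these assumptions, let $h_0$ preserve the boundary metric. Then there is a smooth family of metrics $g_t$, $|t|<\e$, with $g_0=g$, of scalar curvature $R_0$ and inducing $\gamma$ on $\Sigma$, such that $\dot g_0=h_0+vg$, where
$$Jv=-DR(h_0),\qquad v|_\Sigma=0.$$
\end{lm}

\begin{proof}
Consider the map $(t,w)\mapsto R\big(e^w(g+th_0)\big)-R_0$, where $w\in C^{2,1/2}(\Omega)$ vanishes on $\Sigma$. It is smooth near $(0,0)$ with values in $C^{0,1/2}(\Omega)$. Its derivative in $w$ at $(0,0)$ is $J$, which is an isomorphism. The implicit function theorem gives a curve of zeros $(t,w_t)$ with $w_0=0$. By elliptic regularity, applied to $w_t$ and to its derivatives in $t$, it is smooth on $(-\e;\e)\times\Omega$. Put $g_t:=e^{w_t}(g+th_0)$. Differentiating the equation at $t=0$ gives the equation for $v=\dot w_0$.
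\end{proof}

\section{Proofs of the main theorems}
\label{main}

\subsection{Height deformations}
\label{height}

Let $(\Omega,g)$ have constant scalar curvature $R_0$ and a static potential $V>0$. Choose $\rho_0\in(0;1)$ such that the normal exponential map identifies a collar of $\Sigma$ with $\Sigma\times(-2\rho_0;0]$. There $g=dr^2+\gamma_r$, where $\Sigma=\{r=0\}$ and $\partial_r=\nu$ on $\Sigma$. We extend functions and tensors from $\Sigma$ to the collar by pulling them back under the projection, so that they do not depend on $r$. Fix a smooth function $\chi:(-\infty;0]\to[0;1]$ that equals $1$ near $0$ and vanishes on $(-\infty;-1]$.

For a \emph{height function} $f\in C^\infty(\Sigma)$ and a \emph{depth} $\rho\in(0;\rho_0]$ put
\begin{equation}
\label{Xk}
X:=\chi(r/\rho)\,f\,\partial_r,\qquad k:=-2\chi(r/\rho)\,f\,\II,
\end{equation}
both extended by zero to $\Omega$. The field $X$ raises the boundary by $f$, and $k$ undoes the resulting change of the boundary metric. Indeed, by~\eqref{lie} the tensor $h_0:=\Lie_Xg+k$ preserves the boundary metric.

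\begin{dfn}
The \emph{height deformation} associated with $(f,\rho)$ is the family $g_t$ given by Lemma~\ref{correct} for $h_0=\Lie_Xg+k$.
\end{dfn}

As $R_0$ is constant, $DR(\Lie_Xg)=0$. Hence
\begin{equation}
\label{h}
h:=\dot g_0=\Lie_Xg+\ell,\qquad\ell:=k+vg,\qquad Jv=-DR(k),\qquad v|_\Sigma=0,
\end{equation}
and $DR(h)=DR(\ell)=0$. We put $m(t):=\int_\Sigma VH_{g_t}$. The function $V$ and the area element of $\Sigma$ do not depend on $t$.

\subsection{Statements of the main lemmas}

The first lemma is the second variation formula. The part $\Lie_Xg$ of $h$ is the largest one, and it is essential that it does not appear in the error term.

\begin{lm}[Main Lemma I]
There is a constant $C$, depending only on $(\Omega,g,V)$, such that every height deformation satisfies $m'(0)=0$ and
$$\Big|m''(0)+\int_\Sigma P(\nabla f,\nabla f)\Big|\leq C\,\mathcal E(f,\rho),$$
where
$$\mathcal E(f,\rho):=\|\ell\|^2_{W^{1,2}(\Omega)}+\int_\Sigma|f|\big(|f|+|\nabla f|+|\partial_\nu v|\big).$$
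\end{lm}

For a height function supported in a ball of radius $\rho$, the tensor $k$ lives in a set of volume about $\rho^n$, whereas the main term is an integral over a set of area about $\rho^{n-1}$. The second lemma says that the conformal correction does not destroy this difference in order.

Let $p\in\Sigma$, let $x$ be normal coordinates on $\Sigma$ centered at $p$, and let $b$ be a smooth function with compact support in the open unit ball of $\R^{n-1}$. For small $\rho$ define $f_\rho(x):=\rho\,b(x/\rho)$, extended by zero to $\Sigma$.

\begin{lm}[Main Lemma II]
As $\rho\to0$, we have $\mathcal E(f_\rho,\rho)=O(\rho^{n-1/2})$.
\end{lm}

\subsection{Proof of Theorem~\ref{C}}

Let $p$ be a point where $P$ has a negative eigenvalue. Choose normal coordinates in which $P_p$ is diagonal, with entries $\lambda_1,\ldots,\lambda_{n-1}$ and $\lambda_1<0$. Take a non-zero smooth function $\beta$ with compact support in the open unit ball, and put $b(x):=\beta(Nx_1,x_2,\ldots,x_{n-1})$ with $N\geq1$. Then
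$$q:=\int_{\R^{n-1}}P_p(\nabla b,\nabla b)=N\lambda_1\int(\partial_1\beta)^2+\frac1N\sum_{i\geq2}\lambda_i\int(\partial_i\beta)^2.$$
Fix $N$ so large that $q<0$. A change of variables gives
$$\int_\Sigma P(\nabla f_\rho,\nabla f_\rho)=q\rho^{n-1}+O(\rho^n).$$
By Main Lemmas I and II, the height deformation associated with $(f_\rho,\rho)$ satisfies $m'(0)=0$ and
$$m''(0)=-q\rho^{n-1}+O(\rho^{n-1/2}).$$
This is positive for sufficiently small $\rho$. Fixing such a $\rho$ completes the proof. \qed

\begin{rmk}
\label{fillin}
If $\Omega$ is orientable and $H_0>0$, then for small $t\neq0$ the metric $g_t$ is an $R_0$-fill-in of $(\Sigma,\gamma)$ with $\int_\Sigma VH_{g_t}>\int_\Sigma VH_0$. Moreover, $g_t\to g$ in $C^\infty$ as $t\to0$.
\end{rmk}

\subsection{Proofs of Theorems~\ref{A} and~\ref{B}}

We first pass from strictly convex to convex domains. This is a routine approximation.

\begin{lm}
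\label{weak}
Inequality~\eqref{st} holds for every convex domain in $\E^3$. Inequality~\eqref{sth} holds for every convex domain in $\Hy^3$ and every interior point $o$.
\end{lm}

\begin{proof}
Let $R_0$ be $0$ or $-6$ respectively, and let $(M,\hat g)$ be an $R_0$-fill-in of $(\Sigma,\gamma)$, with scalar curvature $\hat R$. Solve $-\Delta w=1$ on $M$ with $w|_\Sigma=0$. Then $w\geq0$. For $s>0$ the metric $\hat g_s:=(1+sw)^4\hat g$ induces $\gamma$ on $\Sigma$. Its scalar curvature is
$$8s(1+sw)^{-5}+\hat R(1+sw)^{-4}>R_0,$$
since $\hat R\geq R_0$ and $R_0\leq0$. Its boundary mean curvature is $H+4s\,\partial_\nu w$, which is positive for small $s$.

There are strictly convex surfaces $\Sigma_j$ converging smoothly to $\Sigma$. In $\E^3$, put the origin inside the domain, let $G$ be its gauge function, and take $\Sigma_j=\{y:G(y)+|y|/j=1\}$. In $\Hy^3$ do the same in the Klein model, where strict convexity has the same meaning for both metrics. Identify $\Sigma_j$ with $\Sigma$ by radial projection. The induced metrics $\gamma_j$ converge smoothly to $\gamma$.

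Extending $\gamma_j-\gamma$ over a fixed collar and adding it to $\hat g_s$, we obtain metrics on $M$ that induce $\gamma_j$ and converge smoothly to $\hat g_s$. For large $j$ they are $R_0$-fill-ins of $\Sigma_j$. Apply Theorem~\ref{st1} or Theorem~\ref{st2} to them. Then let $j\to\infty$, and finally $s\to0$.
\end{proof}

A domain in $\E^3$ or $\Hy^3$ with $\II\geq0$ is convex, since a closed connected locally convex set is convex. Thus the boundary of a non-convex domain has a point where $\II$, and hence $T$, has a negative eigenvalue.

\begin{proof}[Proof of Theorem~\ref{A}]
If $\Omega$ is convex, use Lemma~\ref{weak}. Otherwise take $V=1$, so that $P=T$, and apply Theorem~\ref{C} and Remark~\ref{fillin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
(1) If $\Omega$ is convex, use Lemma~\ref{weak}. Otherwise let $T$ have a negative eigenvalue at $p$. Let $o$ be the point at a small distance $s$ from $p$ along the inward normal. For $V=V_o$ we have at $p$
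$$P=(\cosh s)\,T+(\sinh s)\,\gamma.$$
This has a negative eigenvalue for small $s$. By Theorem~\ref{C} and Remark~\ref{fillin}, inequality~\eqref{sth} fails for this $o$.

(2) Let $\kappa<1$ be a principal curvature at $p$. It is also an eigenvalue of $T$. Choose $s>0$ with $\tanh s>\kappa$, and let $o'$ be the point at distance $s$ from $p$ along the outward normal. For $V=V_{o'}$ we have at $p$
$$P=(\cosh s)\,T-(\sinh s)\,\gamma,$$
which has a negative eigenvalue. Theorem~\ref{C} and Remark~\ref{fillin} give fill-ins of the required kind with
$$-\langle o',\mathbf m\rangle=\int_\Sigma V_{o'}(H_0-H)<0.$$
So $\mathbf m$ is neither zero nor future-directed causal. By (1), we have $-\langle o,\mathbf m\rangle\geq0$ for an interior point $o$. So $\mathbf m$ is not past-directed causal either. Hence it is spacelike.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{alldim}]
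Near the north pole the unit sphere is the graph of $u(x)=\sqrt{1-|x|^2}$, $x\in\R^{n-1}$. Take the harmonic polynomial $Q(x):=n(x_2^2-x_1^2)$. For small $\e>0$ define
$$\eta(x):=1-\chi\big(\e\log(|x|/\e)\big)\quad\text{for }0<|x|\leq\e,$$
and put $\eta(0)=1$ and $\eta=0$ for $|x|>\e$. This function is smooth, equals $1$ near the origin, and satisfies $|x||\nabla\eta|+|x|^2|\nabla^2\eta|=O(\e)$.

Replace $u$ by $u_\e:=u+\eta Q$. For $|x|\leq\e$ we have
$$|\nabla u_\e|=O(\e),\qquad|\nabla^2u_\e|=O(1),\qquad\Delta u_\e=-(n-1)+O(\e).$$
Hence the new hypersurface is $C^1$-close to the sphere, is star-shaped, and has $H_0=n-1+O(\e)>0$. At the north pole $H_0=n-1$, and one principal curvature equals $1+2n$. So $T$ has the eigenvalue $-n-2$ there. Apply Theorem~\ref{C} with $V=1$, and Remark~\ref{fillin}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lambda}]
Let $(\Omega,g)$ be a $0$-fill-in attaining $\Lambda(\Sigma,\gamma)$. It is flat by~\cite{MM}; we recall the argument for completeness.

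Solve $-8\Delta\varphi+R\varphi=0$ with $\varphi|_\Sigma=1$. Then $\varphi>0$. For small $s>0$ the metric $(1-s+s\varphi)^4g$ has non-negative scalar curvature and boundary mean curvature $H+4s\,\partial_\nu\varphi>0$. It increases the total mean curvature by $\frac s2\int_\Omega R\varphi$. Hence $R=0$.

Next apply Lemma~\ref{correct} to $h_0=\zeta\Ric$, where $\zeta\geq0$ has compact support in the interior. By Lemma~\ref{green} with $W=1$, the derivative of the total mean curvature along this family is $-\frac12\int_\Omega\zeta|\Ric|^2$. It must vanish. So $\Ric=0$, and $g$ is flat as the dimension is three.

Now $V=1$ is a static potential. By Theorem~\ref{C} and Remark~\ref{fillin}, maximality implies $T\geq0$, that is, $\II\geq0$. By the Gauss equation, the Gaussian curvature of $\gamma$ is non-negative. This proves (1).

Let $\Sigma$ be a sphere. The universal cover of $\Omega$ is complete and flat with locally convex boundary, so it develops isometrically onto a closed convex subset of $\E^3$. This subset has a compact boundary component, hence it is compact. The deck group acts on it freely by isometries and fixes its centroid, so it is trivial. Thus $\Omega$ is a convex domain in $\E^3$. The converse is Lemma~\ref{weak}.
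\end{proof}

\section{Proofs of the main lemmas}
\label{lemmas}

We use the notation of Subsection~\ref{height}.

\subsection{First variation formula}

For any metric $g'$ on $\Omega$ put $E(g'):=L^*_{g'}V$, keeping the function $V$ fixed. Thus $E(g)=0$. Denote by $E'$ the linearization of $E$ at $g$. It is a linear differential operator of second order on symmetric 2-tensors, whose coefficients are smooth and depend only on $g$ and $V$.

Along the height deformation the scalar curvature and the boundary metric do not change. So Lemma~\ref{green}, applied to the metric $g_t$, the tensor $\dot g_t$ and $W=V$, gives
$$2m'(t)=\int_\Omega\langle E(g_t),\dot g_t\rangle_{g_t}\,d\mathrm{vol}_{g_t}.$$
Since $E(g_0)=0$, we obtain
\begin{equation}
\label{second}
m'(0)=0,\qquad 2m''(0)=\int_\Omega\langle E'(h),h\rangle.
\end{equation}

\subsection{Proof of Main Lemma I}

In this subsection $O(\cdot)$ has constants that depend only on $(\Omega,g,V)$, and we abbreviate
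$$\mathcal E:=\mathcal E(f,\rho),\qquad\sigma:=|f|+|\nabla f|+|\partial_\nu v|.$$
Thus $\sigma$ is a function on $\Sigma$, and $\int_\Sigma|f|\sigma\leq\mathcal E$.

The expression $L_g^*V$ is natural under diffeomorphisms acting on both $g$ and $V$. Differentiate the identity $L_g^*V=0$ along the local flow of $X$ in the interior of $\Omega$. This gives
$$E'(\Lie_Xg)=-L_g^*W,\qquad W:=X(V),$$
and by continuity the same holds up to the boundary. Together with~\eqref{h} and~\eqref{second} this yields
\begin{equation}
\label{three}
2m''(0)=\int_\Omega\langle E'(\ell),\Lie_Xg\rangle-\int_\Omega\langle L_g^*W,h\rangle+\int_\Omega\langle E'(\ell),\ell\rangle.
\end{equation}
We treat the three integrals in turn, after describing what $\ell$ does on the boundary.

\begin{prop}
\label{bdry}
On $\Sigma$ we have $|\ell|=O(|f|)$ and $|\nabla\ell|=O(\sigma)$. If $\delta$ denotes the derivative at $s=0$ along the family $g+s\ell$, then
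$$\delta\gamma=-2f\,\II,\qquad\delta\nu=0,\qquad\delta R=0,\qquad\delta\II=\tfrac12(\partial_\nu v)\gamma,\qquad\delta H=O(\sigma).$$
\end{prop}

Indeed, near $\Sigma$ the cut-off equals $1$, so $k=-2f\,\II$ does not depend on $r$ and has no normal components. Also $v$ vanishes on $\Sigma$. This gives the two bounds and the formulas for $\delta\gamma$ and $\delta\nu$. We have $\delta R=DR(\ell)=0$. Near $\Sigma$ the metric $g+sk$ equals $dr^2+\gamma_r+sk$, so its second fundamental form $\frac12\partial_r(\gamma_r+sk)$ does not depend on $s$. The conformal variation $vg$ contributes $\frac12(\partial_\nu v)\gamma$ to $\delta\II$. Finally, $\delta H=\tr_\gamma\delta\II-\langle\II,\delta\gamma\rangle=O(\sigma)$.
\vskip+0.2cm

\begin{prop}
\label{first}
$\displaystyle\int_\Omega\langle E'(\ell),\Lie_Xg\rangle=-2\int_\Sigma V\,T(\nabla f,\nabla f)+O(\mathcal E).$
\end{prop}

Linearize~\eqref{bianchi}, written for the function $V$, in the direction $\ell$. Since $E(g)=0$ and $DR(\ell)=0$, we get $\dv E'(\ell)=0$. As $X=f\nu$ on $\Sigma$, the divergence theorem gives
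\begin{equation}
\label{flux}
\int_\Omega\langle E'(\ell),\Lie_Xg\rangle=2\int_\Sigma f\,E'(\ell)(\nu,\nu).
\end{equation}
Now linearize~\eqref{normal}, again for the function $V$. By Claim~\ref{bdry}, the variations of $\Delta_\gamma V$, $H\partial_\nu V$, $R$, $H^2$ and $|\II|^2$ are all $O(\sigma)$. Hence
$$E'(\ell)(\nu,\nu)=\tfrac12V\,\delta R_\gamma+O(\sigma).$$
Formula~\eqref{DR}, applied on $(\Sigma,\gamma)$ to $\delta\gamma=-2f\,\II$, gives
$$\delta R_\gamma=-2\langle\II,\nabla^2f\rangle+2H_0\Delta_\gamma f+O(|f|+|\nabla f|)=2\langle T,\nabla^2f\rangle+O(\sigma).$$
So the right-hand side of~\eqref{flux} is $2\int_\Sigma fV\langle T,\nabla^2f\rangle+O(\mathcal E)$. Integrate by parts on $\Sigma$. The term in which the derivative falls on $VT$ is $O(\int_\Sigma|f||\nabla f|)$, and Claim~\ref{first} follows.
\vskip+0.2cm

\begin{prop}
\label{secondterm}
$\displaystyle\int_\Omega\langle L_g^*W,h\rangle=2\int_\Sigma(\partial_\nu V)|\nabla f|^2+O(\mathcal E).$
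\end{prop}

The tensor $h$ preserves the boundary metric, and $DR(h)=0$. By Lemma~\ref{green}, the left-hand side equals $2\int_\Sigma W\,DH(h)$. On $\Sigma$ we have $W=f\,\partial_\nu V$. By~\eqref{lie} and Claim~\ref{bdry},
$$DH(h)=DH(\Lie_Xg)+DH(\ell)=-\Delta_\gamma f+O(\sigma).$$
One integration by parts on $\Sigma$ proves Claim~\ref{secondterm}.
\vskip+0.2cm

\begin{prop}
\label{third}
$\displaystyle\int_\Omega\langle E'(\ell),\ell\rangle=O(\mathcal E).$
\end{prop}

The operator $E'$ has order two and smooth coefficients. After one integration by parts in its leading term, the integral is bounded in absolute value by a constant multiple of
$$\|\ell\|^2_{W^{1,2}(\Omega)}+\int_\Sigma|\ell||\nabla\ell|.$$
By Claim~\ref{bdry}, the boundary integral is $O(\int_\Sigma|f|\sigma)$. This proves Claim~\ref{third}.
\vskip+0.2cm

Substituting Claims~\ref{first}--\ref{third} into~\eqref{three}, we obtain
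$$m''(0)=-\int_\Sigma\Big(V\,T(\nabla f,\nabla f)+(\partial_\nu V)|\nabla f|^2\Big)+O(\mathcal E).$$
By~\eqref{P}, this is Main Lemma I. \qed

\subsection{Proof of Main Lemma II}

Now $f=f_\rho$, and $C$ denotes constants that may depend on $b$ and $\chi$, but not on $\rho$. By~\eqref{Xk},
$$|\nabla^jf|\leq C\rho^{1-j},\qquad|\nabla^jk|\leq C\rho^{1-j}\qquad(j=0,1,2).$$
The support of $f$ has area at most $C\rho^{n-1}$, and the support of $k$ has volume at most $C\rho^n$. Therefore
\begin{equation}
\label{kbounds}
\|k\|^2_{W^{1,2}(\Omega)}\leq C\rho^n,\qquad\|DR(k)\|_{L^{2n}(\Omega)}\leq C\rho^{-1/2}.
\end{equation}

We need two estimates for $v$. First, multiply the equation $Jv=-DR(k)$ by $v$ and integrate by parts once in~\eqref{DR}. There are no boundary terms, because $v$ vanishes on $\Sigma$. By~\eqref{coercive},
$$c\,\|v\|^2_{W^{1,2}(\Omega)}\leq-\int_\Omega v\,DR(k)\leq C\|v\|_{W^{1,2}(\Omega)}\|k\|_{W^{1,2}(\Omega)}.$$
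Together with~\eqref{kbounds} this shows that $\ell=k+vg$ satisfies
\begin{equation}
\label{lbound}
\|\ell\|^2_{W^{1,2}(\Omega)}\leq C\rho^n.
\end{equation}

Second, the Dirichlet problem for the fixed operator $J$ has trivial kernel. So the $L^p$-estimate~\cite[Chapter 9]{GT} with $p=2n$, followed by the Sobolev embedding $W^{2,2n}\subset C^1$, gives
$$\sup_\Omega|\nabla v|\leq C\|v\|_{W^{2,2n}(\Omega)}\leq C\|DR(k)\|_{L^{2n}(\Omega)}\leq C\rho^{-1/2}.$$
Hence
$$\int_\Sigma|f|\big(|f|+|\nabla f|+|\partial_\nu v|\big)\leq C\rho^{n-1}\cdot\rho\cdot\big(\rho+1+\rho^{-1/2}\big)\leq C\rho^{n-1/2}.$$
Adding~\eqref{lbound}, we get $\mathcal E(f_\rho,\rho)\leq C\rho^{n-1/2}$. \qed

\end{document}
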